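# Orlov's dimension conjecture for ruled surfaces and cubic threefolds, and the bound $2d-1$

Claude

*Autonomous unpublished manuscript*

**Abstract.** Orlov conjectured that the derived category of a smooth projective variety of dimension $d$ has Rouquier dimension $d$. We prove this for all rational and birationally ruled surfaces, for blow-ups of $\mathbb P^n$ at arbitrarily many points, and for all smooth complex cubic threefolds. We lower Rouquier's general upper bound from $2d$ to $2d-1$. On every smooth projective surface, we prove the conjectured bound for complexes of any fixed cohomological amplitude.

## 1. Introduction

Varieties are integral, over an algebraically closed field $\Bbbk$. For an object $G$ of a triangulated category, $\langle G\rangle_r$ denotes the objects built from $G$ using shifts, finite sums, summands and at most $r-1$ cones. The *Rouquier dimension* $\operatorname{Rdim}X$ is the least $n$ such that $D^b(\operatorname{coh}X)=\langle G\rangle_{n+1}$ for some $G$.

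Rouquier [Ro] proved that this number is finite for varieties. Aihara and Takahashi [AT] proved finiteness for equicharacteristic complete local rings with perfect residue field, and compared the invariant with Krull dimension. The central problem is to determine its value. For smooth quasi-projective $X$ of dimension $d$, Rouquier showed that
$$d\le \operatorname{Rdim}X\le 2d,$$
and his lower bound also holds for singular varieties [Ro, §7]. Orlov [Or] conjectured that $\operatorname{Rdim}X=d$ in the smooth case.

### Previous results

The known cases of the conjecture include:

- smooth affine varieties, projective spaces, quadrics and Grassmannians [Ro];
- curves [Or];
- del Pezzo and Hirzebruch surfaces, and the Fano threefolds $V_5$ and $V_{22}$ [BF];
- certain varieties of Fermat type [BFK];
- blow-ups of $\mathbb P^2$ at up to nine points, and of $\mathbb P^n$ at up to three points [Pi];
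- certain log Calabi–Yau surfaces [BC];
- toric varieties [FH, HHL];
- regular quasi-affine schemes [Ol1].

Olander [Ol1] also obtained the expected bound on every smooth projective variety when infinitely many generators are allowed.

To my knowledge, $2d$ has remained the best general upper bound. Lank and Peng [LP] recently extended it to rational singularities. This bound comes from resolving the diagonal, a method that cannot give less than $2d$ even for curves of positive genus [Ol2].

### New results

**Theorem A.** *Orlov's conjecture holds for:*

1. *every smooth quasi-projective surface birational to $C\times\mathbb P^1$ for some curve $C$, in particular every rational surface;*
2. *the blow-up of $\mathbb P^n$ at any finite set of points, for every $n$;*
3. *every smooth cubic threefold over $\mathbb C$.*

**Theorem B.** *Every smooth projective variety $X$ of dimension $d\ge1$ satisfies $\operatorname{Rdim}X\le 2d-1$.*

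For $d=1$ this is Orlov's theorem on curves.

**Theorem C.** *Let $X$ be smooth projective of dimension $d\ge2$, and let $w\ge0$. There is an object $G$ such that $\langle G\rangle_{2d-1}$ contains every complex with coherent cohomology concentrated in $w+1$ consecutive degrees.*

In particular, on any smooth projective surface, one object builds all coherent sheaves with two cones. This is optimal: Rouquier's proof of the lower bound shows that one cone does not suffice for a general skyscraper sheaf.

**Corollary D.** *Let $Z$ be a quasi-projective variety of dimension $d\ge1$ with rational singularities. Assume that $\operatorname{char}\Bbbk=0$ or $d=2$. Then $d\le\operatorname{Rdim}Z\le2d-1$. If $Z$ is a birationally ruled surface, then $\operatorname{Rdim}Z=2$.*

For $Z=\operatorname{Spec}R$, this concerns the invariant $\dim D^b(\operatorname{mod}R)$ of [AT].

The full conjecture is not proved here. For an arbitrary non-ruled surface we obtain only $\operatorname{Rdim}X\in\{2,3\}$, because the object $G$ in Theorem C depends on $w$.

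### Method

By Serre duality, generation in $r$ steps is equivalent to the vanishing of the trace on composites of $r$ ghost maps $E\to E\otimes\omega_X[d]$.

The main point is that ghost resolutions for an arbitrary object $G$ can be chosen with Castelnuovo–Mumford regularity independent of $G$ (§3). Cyclicity of the trace then lets us replace $E$ by successively more regular objects, until the map must vanish (§4). A filtered version removes the bound on the amplitude (§5). We work relative to a fibration, and the resulting bound is sharp when the base is a curve.

## 2. Ghosts and traces

Let $X$ be smooth projective of dimension $d\geq 1$. Put $\mathcal D=D^b(\operatorname{coh}X)$ and $S=-\otimes\omega_X[d]$. Serre duality gives traces $\operatorname{tr}_E:\operatorname{Hom}(E,SE)\to\Bbbk$. For $u:E\to F$ and $v:F\to SE$, the pairing $(u,v)\mapsto\operatorname{tr}_E(vu)$ is perfect, and
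$$\operatorname{tr}_E(vu)=\operatorname{tr}_F(S(u)\,v).\tag{1}$$

A morphism $u$ is a *$G$-ghost* if $\operatorname{Hom}(G[i],u)=0$ for all $i$. An *$r$-fold $G$-ghost* is a composite of $r\ge1$ such morphisms. Composing an $r$-fold ghost with any morphism, on either side, gives an $r$-fold ghost.

**Lemma 1.** *The following are equivalent:*

1. *$E\in\langle G\rangle_r$.*
2. *Every $r$-fold $G$-ghost with source $E$ is zero.*
3. *Every $r$-fold $G$-ghost $E\to SE$ has trace zero.*

*Proof.* The implication 1⇒2 is the usual ghost lemma, proved by induction on $r$.

Assume 2. Put $E_0=E$, and let $E_{j+1}$ be the cone of the evaluation map
$$\bigoplus_i\operatorname{Hom}(G[i],E_j)\otimes G[i]\to E_j.$$
The sum is finite, and $E_j\to E_{j+1}$ is a ghost. Thus $E\to E_r$ is zero. So $E$ is a summand of the fibre of this map, which lies in $\langle G\rangle_r$.

Conditions 2 and 3 are equivalent because the trace pairing is perfect. ∎

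## 3. Ghost resolutions of controlled regularity

### The relative setting

Let $\pi:X\to Y$ be a morphism to a projective variety of dimension $e\ge1$. Call a vector bundle $T$ on $X$ *$\pi$-tilting* if:

- $R^p\pi_*(T^\vee\otimes T)=0$ for $p>0$;
- $T$ generates $D(\operatorname{QCoh}\pi^{-1}U)$ for every $U$ in some affine open cover of $Y$.

The basic example is $\pi=\mathrm{id}_X$ and $T=\mathcal O_X$.

Fix such a $T$, and put $\mathcal A=\pi_*\mathcal End(T)$. By tilting theory,
$$\Phi=R\pi_*(T^\vee\otimes-):\mathcal D\to D^b(\operatorname{coh}\mathcal A)$$
is an equivalence. See [HV, Theorem 7.6] for an affine base and [VdB, §3.3] for the globalization.

Let $(\mathcal D^{\le0},\mathcal D^{\ge0})$ be the t-structure transported by $\Phi$. We mark the standard t-structure on $X$ by the subscript "st". Clearly $\mathcal D^{\ge0}_{\rm st}\subset\mathcal D^{\ge0}$ and $\mathcal D^{\le0}_{\rm st}\subset\mathcal D^{\le d}$. Taking orthogonals gives
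$$\mathcal D^{\le0}\subset\mathcal D_{\rm st}^{\le0}\subset\mathcal D^{\le d},\qquad \mathcal D^{\ge0}\subset\mathcal D^{\ge-d}_{\rm st}.\tag{2}$$

Fix an embedding $Y\subset\mathbb P^N$ and write $E(m)=E\otimes\pi^*\mathcal O_Y(m)$. Then $\operatorname{Hom}(T(-m),E[p])=H^p(Y,\Phi E(m))$. Define
$$\mathcal R_n=\{E\in\mathcal D:\ H^p(Y,\Phi E(m))=0\text{ for all }p>0,\ m\ge n\}.$$
These classes increase with $n$ and are closed under extensions and $[1]$. Grothendieck and Serre vanishing give
$$\mathcal D^{\le-e}\subset\mathcal R_n\subset\mathcal D^{\le0},\qquad \bigcup_n\mathcal R_n=\mathcal D^{\le0}.\tag{3}$$

Fix $c\ge N$ such that $H^p(Y,\mathcal A(m))=0$ for $p>0$ and $m\ge c-N$. Put
$$T_n=T(-n-N)\in\mathcal R_{n+c}.$$

The following is a form of Mumford's regularity lemma.

**Lemma 2.** *Let $E\in\mathcal R_n$.*

*(a) Suppose that $P\in\mathcal R_{n'}$ with $n'\ge n+N$, and that $P\to E$ is surjective on $\operatorname{Hom}(T_n,-)$. Then its cone lies in $\mathcal R_{n'}[1]$.*

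*(b) For each $j\ge0$ there is a triangle $Q\to E\to E'$ with $E'\in\mathcal R_{n+jc}[j]$, where $Q$ is an iterated extension of objects $T_{n+ic}[i]$ with $0\le i<j$.*

*Proof.* Put $F=\Phi E$. For $m\ge n+N$ we have $H^p(F(m-p))=0$ for $1\le p\le N$. Tensoring $F(m+1)$ with the exact Koszul complex of the coordinates of $\mathbb P^N$ therefore shows that
$$H^0(F(m))^{\oplus(N+1)}\to H^0(F(m+1))$$
is surjective. By induction, $H^0(\Phi P(m))\to H^0(\Phi E(m))$ is surjective for all $m\ge n+N$. The long exact cohomology sequence gives (a).

For (b), apply (a) to $\operatorname{Hom}(T_n,E)\otimes T_n\to E$, iterate, and use the octahedral axiom. ∎

Put $c_1=ec$. It is essential in the next lemma that $c_1$ does not depend on $H$.

**Lemma 3.** *Fix $n$. Every $H\in\mathcal D$ admits a morphism $H\to H^+$, with $H^+\in\mathcal R_{n+c_1}$, through which every morphism from $H$ to an object of $\mathcal R_n$ factors.*

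*Proof.* By (3), $H\in\mathcal R_n[-b]$ for some $b\ge0$. Apply Lemma 2(b) to $H[b]$ with $j=b$, and shift back. We obtain a triangle $Q\to H\to H'$ with $H'\in\mathcal R_{n+bc}$. Here $Q$ is an iterated extension of objects $T(-m)[-p]$ with $m\ge n$ and $p\ge1$. Thus $\operatorname{Hom}(Q,\mathcal R_n)=0$, and every morphism from $H$ to an object of $\mathcal R_n$ factors through $H'$.

The number $b$ depends on $H$. However, (3) gives
$$H'\in\mathcal D^{\le0}\subset\mathcal R_n[-e].$$
Repeating the construction for $H'$, now with $b=e$, produces $H^+$. ∎

We fix these choices, taking $H\to H^+$ to be the identity when $H\in\mathcal D^{\le-e}$. For any object $G$, we also have
$$\operatorname{Hom}(G[i],\mathcal R_n)=0\quad\text{for }i\ll0.\tag{4}$$
Indeed, $\operatorname{Hom}(G[i],E)$ is dual to $\operatorname{Hom}(E,SG[i])$, and $SG[i]\in\mathcal D^{\ge1}$ for $i\ll0$.

**Lemma 4.** *Given $n$, $r$ and $G$, there is an object $G'$ with the following property. Every $E\in\mathcal R_n$ admits an $r$-fold $G$-ghost*
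$$\varepsilon:E\to E^{(r)},\qquad E^{(r)}\in\mathcal R_{n+rc_1}[r],$$
*through which every $r$-fold $G'$-ghost with source $E$ factors.*

*Proof.* First let $r=1$. For $i\gg0$ we have $(G[i])^+=G[i]$. By (4), we can therefore choose $G'$ so that $\langle G'\rangle_1$ contains $T_n$ and every $(G[i])^+$ with $\operatorname{Hom}(G[i],\mathcal R_n)\ne0$.

Given $E$, choose bases of all the spaces $\operatorname{Hom}(G[i],E)$, and factor each basis element through $(G[i])^+$. Let $P\to E$ be the sum of the resulting maps $(G[i])^+\to E$ and the evaluation map $\operatorname{Hom}(T_n,E)\otimes T_n\to E$. Then
$$P\in\langle G'\rangle_1\cap\mathcal R_{n+c_1}.$$
The cone $E^{(1)}$ lies in $\mathcal R_{n+c_1}[1]$ by Lemma 2(a). The map $E\to E^{(1)}$ is a $G$-ghost by construction. Any $G'$-ghost with source $E$ vanishes on $P$, so it factors through $E^{(1)}$.

For general $r$, repeat this with $n,n+c_1,\dots,n+(r-1)c_1$, shifting each time, and take the sum of the objects $G'$. Consider a composite $f_r\cdots f_1$ of $G'$-ghosts. The map $f_1$ factors through a map $g$ with source $E^{(1)}$, and $f_2g$ is again a $G'$-ghost. The factorization follows by induction. ∎

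### Twisting by the anticanonical bundle

We use two conditions on $T$. The first is a relative version of the condition of Ballard and Favero [BF]. The second is weaker.

- **(V)** $R^p\pi_*(T^\vee\otimes T\otimes\omega_X^{-1})=0$ for $p>0$.
- **(V′)** This sheaf is zero for $p>1$ and is a torsion sheaf on $Y$ for $p=1$.

Condition (V) holds for $\pi=\mathrm{id}_X$ and $T=\mathcal O_X$. Put
$$\mathcal U=\{E\in\mathcal D^{\le1}:\ \mathcal H^1(\Phi E)\text{ is a torsion sheaf on }Y\}.$$
This is the aisle of a bounded t-structure, obtained by tilting $\operatorname{coh}\mathcal A$ at the torsion pair of $\mathcal O_Y$-torsion and torsion-free modules [HRS]. Its heart lies in $\mathcal D^{[0,1]}=\mathcal D^{\geq 0}\cap\mathcal D^{\leq 1}$. Torsion sheaves have support of dimension less than $e$, so
$$\mathcal U\subset\mathcal R_0[-e].\tag{5}$$

**Lemma 5.** *(a) Under (V′), $\mathcal D^{\le0}\otimes\omega_X^{-1}\subset\mathcal U$.*

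*(b) Under (V), there is a constant $c_2$ with $\mathcal R_n\otimes\omega_X^{-1}\subset\mathcal R_{n+c_2}$ for all $n$.*

*Proof.* Let $E\in\mathcal R_n$, and take the triangle $Q\to E\to E'$ of Lemma 2(b) with $j=d+e$. By (2), $E'\otimes\omega_X^{-1}\in\mathcal D^{\le-e}$. This class is contained in $\mathcal U$ and in every $\mathcal R_m$.

The object $Q\otimes\omega_X^{-1}$ is an iterated extension of objects
$$(T\otimes\omega_X^{-1})(-m)[i],\qquad i\ge0,\quad m\le n+(d+e)c.$$
Under (V′) these lie in $\mathcal U$. Together with (3), this proves (a).

Under (V), we have $T\otimes\omega_X^{-1}\in\mathcal R_a$ for some $a$. Then (b) holds with $c_2=a+(d+e)c$. ∎

## 4. Complexes of bounded amplitude

**Proposition 6.** *Assume (V), and put $r=d+\max(1,e-1)$. For every $w\geq 0$ there is an object $G$ with $\mathcal D^{[0,w]}\subset\langle G\rangle_r$.*

*Proof.* Put $\mathcal C(n,b)=\mathcal R_n[-b]\cap\mathcal D^{\ge0}$. By (3), $\mathcal D^{[0,w]}\subset\mathcal C(0,w+e)$. We prove by induction on $b\ge0$ that, for every $n$, the class $\mathcal C(n,b)$ lies in $\langle G'\rangle_r$ for some $G'$.

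Fix $n$ and $b$, and put $n'=n+rc_1+c_2$. If $b<r-d$, take $G=0$. Otherwise $b\ge1$, and by induction we can choose $G$ with
$$\mathcal C(n',b-1)\subset\langle G\rangle_r.$$
This choice is not circular, since $n'$ does not depend on $G$. Let $G'$ be given by Lemma 4 for $n,r,G$.

Let $E\in\mathcal C(n,b)$, and let $f:E\to SE$ be an $r$-fold $G'$-ghost. By Lemma 1, it suffices to show that $\operatorname{tr}_E(f)=0$. Lemma 4, applied to $E[b]$, and Lemma 5(b) give a factorization
$$f:E\xrightarrow{\ \varepsilon\ }SE'\xrightarrow{\ S(g)\ }SE,\qquad E'\in\mathcal R_{n'}[r-d-b],$$
where $\varepsilon$ is an $r$-fold $G$-ghost.

If $b<r-d$, then $E'\in\mathcal D^{\le-1}$. Since $E\in\mathcal D^{\ge0}$, we get $g=0$.

Now suppose $b\ge r-d$. Then $g$ factors as
$$E'\xrightarrow{\ q\ }F\xrightarrow{\ h\ }E,\qquad F=\tau_{\ge0}E'.$$
Consider the triangle $E'\to F\to(\tau_{\le-1}E')[1]$. Its first term lies in $\mathcal R_{n'}[1-b]$, because $r-d\ge1$. Its last term lies in
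$$\mathcal D^{\le-2}\subset\mathcal R_{n'}[2-e]\subset\mathcal R_{n'}[1-b],$$
because $b\ge e-1$. Hence $F\in\mathcal C(n',b-1)\subset\langle G\rangle_r$.

The map $S(q)\,\varepsilon\,h$ is an $r$-fold $G$-ghost with source $F$, so it vanishes. By (1),
$$\operatorname{tr}_E(f)=\operatorname{tr}_E\big(S(h)S(q)\,\varepsilon\big)=\operatorname{tr}_F\big(S(q)\,\varepsilon\,h\big)=0.\qquad∎$$

Taking $\pi=\mathrm{id}_X$ and $T=\mathcal O_X$ proves **Theorem C**.

## 5. Removing the bound on the amplitude

In this section we use the standard stable $\infty$-categorical enhancement of $\mathcal D$, so that cones are functorial.

A *sequence* $B_\bullet$ is a diagram $\cdots\to B_{s-1}\to B_s$ with $B_j=0$ for $j\ll0$. A morphism of sequences is a ladder with a chosen homotopy in each square. In particular, every commutative ladder in $\mathcal D$ lifts to a morphism of sequences. Put
$$\operatorname{gr}_jB=\operatorname{cone}(B_{j-1}\to B_j).$$

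**Lemma 7.** *If $\varphi:B_\bullet\to SB_\bullet$ satisfies $\operatorname{gr}_j\varphi=0$ in $\mathcal D$ for all $j$, then $\operatorname{tr}(\varphi_s)=0$.*

*Proof.* Let $\iota:B_{j-1}\to B_j$ be the structure map. In the stable category of arrows there is a cofibre sequence
$$(SB_{j-1}\xrightarrow{\rm id}SB_{j-1})\longrightarrow(SB_{j-1}\xrightarrow{S\iota}SB_j)\longrightarrow(0\to S\operatorname{gr}_jB).$$
Morphisms from $\iota$ to the last arrow are the same as morphisms $\operatorname{gr}_jB\to S\operatorname{gr}_jB$. Since $\operatorname{gr}_j\varphi=0$, the morphism $(\varphi_{j-1},\varphi_j)$ lifts to the first arrow.

Thus there is $\psi:B_j\to SB_{j-1}$ with $\psi\iota=\varphi_{j-1}$ and $S(\iota)\psi=\varphi_j$. By (1), $\operatorname{tr}\varphi_j=\operatorname{tr}\varphi_{j-1}$. These traces vanish for $j\ll0$. ∎

Call a sequence *$n$-regular* if $B_j\in\mathcal R_n[-j]$ for all $j$. Then $\operatorname{gr}_jB\in\mathcal R_n[-j]$ as well.

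**Lemma 8.** *Given $n$ and $G$, there is an object $G'$ such that every $n$-regular sequence $B_\bullet$, of any length, fits into a cofibre sequence $P_\bullet\to B_\bullet\to B'_\bullet$ with these properties:*

1. *$P_s\in\langle G'\rangle_1$.*
2. *$B'_\bullet[-1]$ is $(n+c_1)$-regular.*
3. *Every map $\operatorname{gr}_jB\to\operatorname{gr}_jB'$ is a $G$-ghost.*

*Proof.* For $i\in\mathbb Z$, use Lemma 3 to define
$$H_i=(G[i])^+,\qquad K_i=(H_i[-2])^+[1],\qquad L_i=\operatorname{cone}(H_i[-1]\to K_i).$$
There is a triangle $K_i\to L_i\to H_i$, with $K_i\in\mathcal R_{n+c_1}[1]$ and $L_i\in\mathcal R_{n+c_1}$.

For $i\gg0$ the map $H_i[-1]\to K_i$ is the identity, so $L_i=0$. By (4), we may define $G'$ as the finite sum of $T_n$ and those nonzero $L_i$ for which $\operatorname{Hom}(G[i],\mathcal R_n)\ne0$.

We take $P_\bullet$ to be a finite sum of sequences of two kinds, each mapping to $B_\bullet$.

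*First kind.* For each $j$ and each element of a basis of $\operatorname{Hom}(T_n[-j],B_j)$, take the sequence that is zero before position $j$ and constantly $T_n[-j]$ from position $j$ on. The basis element defines its map to $B_\bullet$.

*Second kind.* For each $i,j$, let $x$ run through a basis of $\operatorname{Hom}(G[i-j],\operatorname{gr}_jB)$. By Lemma 3, $x$ factors through a map $x':H_i[-j]\to\operatorname{gr}_jB$. Since $B_{j-1}\in\mathcal R_n[1-j]$, Lemma 3 also gives a commutative square
$$\begin{array}{ccc}H_i[-j-1]&\longrightarrow&K_i[-j]\\ {\scriptstyle x'[-1]}\downarrow\ \ &&\downarrow\\ (\operatorname{gr}_jB)[-1]&\longrightarrow&B_{j-1}.\end{array}$$
Choose a homotopy and take horizontal cones. We obtain a morphism of arrows
$$(K_i[-j]\to L_i[-j])\longrightarrow(B_{j-1}\to B_j)$$
that induces $x'$ on cones. Extend its source by zero to the left and constantly to the right. This is a sequence with a map to $B_\bullet$.

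Property 1 holds by the choice of $G'$.

For every $j$ we have $P_j\in\mathcal R_{n+c_1}[-j]$. The summands of the first kind make $P_j\to B_j$ surjective on $\operatorname{Hom}(T_n[-j],-)$. Lemma 2(a) gives property 2.

The summands of the second kind make $\operatorname{gr}_jP\to\operatorname{gr}_jB$ surjective on $\operatorname{Hom}(G[i],-)$ for all $i$. This gives property 3. ∎

**Proposition 9.** *Assume (V′), and let $r\ge d+e$. If $\mathcal D^{[0,1]}\subset\langle G\rangle_r$ for some $G$, then $\operatorname{Rdim}X\le r-1$.*

*Proof.* Let $G'$ be the sum of the objects given by Lemma 8 for $G$ and $n=0,c_1,\dots,(r-1)c_1$. Let $E\in\mathcal D$, and let $f:E\to SE$ be an $r$-fold $G'$-ghost. By Lemma 1, it suffices to show that $\operatorname{tr}f=0$.

Let $E_j\to E$ be the truncation of $E$ into the aisle $\mathcal U[e-j]$, and choose $s$ with $E_s=E$. By (5), the sequence $E_\bullet$ is $0$-regular. Each $\operatorname{gr}_jE$ is a shift of an object of $\mathcal D^{[0,1]}$, so it lies in $\langle G\rangle_r$.

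Apply Lemma 8 successively $r$ times, shifting each time. We obtain a morphism of sequences
$$\varepsilon:E_\bullet\to B_\bullet,\qquad B_j\in\mathcal D^{\le0}[r-j].$$
Each $\operatorname{gr}_j\varepsilon$ is an $r$-fold $G$-ghost with source $\operatorname{gr}_jE$, and hence is zero. As in Lemma 4, property 1 shows that $f$ factors through $\varepsilon_s$. Write $f=S(g_s)\,\varepsilon_s$, with $g_s:S^{-1}B_s\to E$.

By Lemma 5(a) and the inequality $r\ge d+e$,
$$S^{-1}B_j\in\mathcal U[r-d-j]\subset\mathcal U[e-j].$$
By descending induction on $j$ and the universal property of truncation, $g_s$ extends to a morphism of sequences $g:S^{-1}B_\bullet\to E_\bullet$.

The composite $S(g)\,\varepsilon$ is zero on every graded piece, and its last component is $f$. Lemma 7 gives $\operatorname{tr}f=0$. ∎

Since $d+\max(1,e-1)\le d+e$, Propositions 6 and 9 combine to give our general bound.

**Theorem 10.** *Let $X$ be a smooth projective variety, and let $\pi:X\to Y$ be a morphism to a projective variety of positive dimension. If there is a $\pi$-tilting bundle satisfying (V), then*
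$$\operatorname{Rdim}X\le\dim X+\dim Y-1.$$
*In particular, if $Y$ is a curve, then $X$ satisfies Orlov's conjecture.*

Taking $\pi=\mathrm{id}_X$ and $T=\mathcal O_X$ proves **Theorem B**.

## 6. Proofs of Theorem A and Corollary D

By Rouquier's lower bound, only upper bounds are needed. We use the following standard observation; compare [AT, §3].

**Lemma 11.** *Rouquier dimension does not increase on passing to an open subvariety. If $\rho:X\to Z$ is a proper morphism of varieties and $\mathcal O_Z\to R\rho_*\mathcal O_X$ splits, then $\operatorname{Rdim}Z\le\operatorname{Rdim}X$.*

*Proof.* Restriction to an open subset is essentially surjective, which gives the first claim.

By the projection formula, each $E\in D^b(\operatorname{coh}Z)$ is a retract of $R\rho_*L\rho^*E$. For $a\gg0$, the retraction factors through $R\rho_*\tau_{\ge-a}L\rho^*E$, for degree reasons. So every $E$ is a summand of the direct image of a bounded complex, which gives the second claim. ∎

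The splitting holds for birational morphisms of smooth projective varieties and for resolutions of rational singularities. In characteristic zero, the trace map gives it for any generically finite surjection of smooth projective varieties.

### 6.1. Ruled surfaces

**Proposition 12.** *Let $\pi:X\to Y$ be a morphism of projective varieties, with $X$ smooth of dimension $d\ge2$. Suppose that all fibres have dimension at most one, that $R\pi_*\mathcal O_X=\mathcal O_Y$, and that the generic fibre is a smooth curve of genus zero. Then $\operatorname{Rdim}X\le2d-2$.*

*Proof.* We recall Van den Bergh's construction of a tilting bundle [VdB, §3]. Let $L$ be very ample on $X$. For $a\gg0$, choose a surjection $\mathcal O_Y(-a)^{\oplus t}\to R^1\pi_*L^{-1}$ and lift it, by the Leray spectral sequence, to an extension
$$0\to\pi^*\mathcal O_Y(a)^{\oplus t}\to M\to L\to0.$$
The dual sequence shows that $R^1\pi_*M^\vee=0$. Put $T=\mathcal O_X\oplus M$.

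Since $R^1\pi_*\mathcal O_X=0$, the bundle $T$ is relatively globally generated. Thus, locally over $Y$, the bundle $T^\vee\otimes T$ is a quotient of a sum of copies of $T^\vee$. The functor $R^1\pi_*$ is right exact, so $R^1\pi_*(T^\vee\otimes T)=0$.

Near any closed fibre, $L$ is generated by two sections. The resulting sequence $0\to L^{-1}\to\mathcal O^{\oplus2}\to L\to0$ shows that, locally over $Y$, the bundle $T$ generates all powers of $L$. Hence $T$ is $\pi$-tilting.

On the generic fibre, $\omega_X^{-1}$ is globally generated. There $T^\vee\otimes T\otimes\omega_X^{-1}$ is a quotient of a sum of copies of $T^\vee\otimes T$, so it has no $H^1$. This proves (V′).

By (2), the objects of $\mathcal D^{[0,1]}$ have uniformly bounded standard amplitude. Theorem C places them in $\langle G\rangle_{2d-1}$ for some $G$. Now apply Proposition 9 with $e=d-1$ and $r=2d-1$. ∎

A smooth projective surface birational to $C\times\mathbb P^1$, with $C$ smooth projective, receives a birational morphism from an iterated point blow-up $X$ of $C\times\mathbb P^1$. Proposition 12 applies to $X\to C$ and gives $\operatorname{Rdim}X\le2$. Smooth quasi-projective surfaces have smooth projective compactifications, so Lemma 11 proves **Theorem A(1)**.

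For **Corollary D**, choose a projective resolution of $Z$ and a smooth projective compactification of it. Then apply Lemma 11 together with Theorems B and A(1).

### 6.2. Blow-ups of projective space

Let $n\ge2$, and fix finitely many points of $\mathbb P^n$. Blowing up a general linear subspace of codimension two gives a $\mathbb P^{n-1}$-bundle $P\to\mathbb P^1$ in which the points lie in distinct fibres. Let $\sigma:X\to P$ be their blow-up, and let $\pi:X\to\mathbb P^1$ be the projection. By Lemma 11 and Theorem 10, it suffices to find a $\pi$-tilting bundle satisfying (V).

Let $H$ be the relative hyperplane class and $D$ the exceptional divisor of $\sigma$. Put
$$T=\bigoplus_{i=0}^{n-1}\mathcal O(iH-iD)\ \oplus\ \bigoplus_{i=1}^{n-1}\mathcal O(iH-(i-1)D).$$

All conditions are local on the base. Away from the special fibres, the summands of $T$ are those of Beilinson's bundle, and the conditions are clear. Near a special fibre we may replace $X$ by the blow-up of $\mathbb P^{n-1}\times U$ at the point $x_1=\dots=x_{n-1}=t=0$. Here $U$ is affine, $t$ is a local parameter, and $x_0,\dots,x_{n-1}$ are homogeneous coordinates.

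*Vanishing.* We claim that $\mathcal O(jH-aD)$ has no higher cohomology when
$$j>-n,\qquad -(n-1)\le a\le j+1.\tag{6}$$
If $a\le0$, then $R\sigma_*\mathcal O(-aD)=\mathcal O$, and the claim follows from $j>-n$. If $a>0$, then $R\sigma_*\mathcal O(-aD)=\mathfrak m^a$, where $\mathfrak m$ is the ideal of the point. Since $j\ge a-1$, the sections of $\mathcal O(jH)$ surject onto $\mathcal O/\mathfrak m^a$, and the claim follows again.

The summands of $T^\vee\otimes T$ have $|j|,|a|\le n-1$ and $a\le j+1$, so they satisfy (6). Tensoring with $\omega_X^{-1}$ replaces $(j,a)$ by $(j+n,a+n-1)$, which preserves (6). This proves both required vanishing statements.

*Generation.* Write $\mathcal O(a,b)=\mathcal O(aH+b(H-D))$. The thick subcategory generated by $T$ contains $\mathcal O(0,b)$ for $0\le b\le n-1$ and $\mathcal O(1,b)$ for $0\le b\le n-2$. We use three Koszul complexes.

1. The sections $x_1,\dots,x_{n-1}$ of $\mathcal O(0,1)$ cut out a curve $\Sigma\cong U$ on which every $\mathcal O(a,b)$ is trivial. For each $a$, their Koszul complex resolves $\mathcal O_\Sigma$ by sums of $\mathcal O(a,0),\dots,\mathcal O(a,n-1)$. Taking $a=0$ gives us $\mathcal O_\Sigma$. Taking $a=1$ then gives us $\mathcal O(1,n-1)$.
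2. The sections $x_1,\dots,x_{n-1},tx_0$ of $\mathcal O(0,1)$ have no common zero. Their Koszul complex gives $\mathcal O(0,b)$ and $\mathcal O(1,b)$ for all $b$.
3. The section $x_0$ of $\mathcal O(1,0)$ and the equation of $D$, a section of $\mathcal O(1,-1)$, have no common zero. Their Koszul complex gives all $\mathcal O(a,b)$.

These include all powers of the ample bundle $\mathcal O(1,1)$, so $T$ generates. This proves **Theorem A(2)**. ∎

### 6.3. Cubic threefolds

Let $V\subset\mathbb P^4_{\mathbb C}$ be a smooth cubic. We use standard facts about cubic and weak del Pezzo surfaces from [Do, Chapters 8–9].

*Step 1: a smooth family of surfaces dominating $V$.* Take a Lefschetz pencil $\widetilde V\to\mathbb P^1$ of hyperplane sections. Its fibres are cubic surfaces with at most one node. Let $C\to\mathbb P^1$ be the Galois cover defined by the monodromy on the 27 lines. The local monodromies are reflections, so the ramification index over each nodal fibre is two. Therefore the singularities of
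$$W=\widetilde V\times_{\mathbb P^1}C$$
are nodes $xy=z^2-t^2$, where $t$ is a parameter on $C$.

The 27 lines of the generic fibre are defined over $\mathbb C(C)$. Their closures in $W$ are $\mathbb P^1$-bundles over $C$. Every node of $W$ lies on one of these surfaces: a node of a cubic surface lies on a line, and the relative scheme of lines is finite and flat over $C$.

Blow up these 27 surfaces successively, taking strict transforms. Such a blow-up changes nothing at smooth points of the threefold. At a node on the surface, it is a small resolution. By Atiyah's local computation [At], the result is a smooth projective morphism $\pi:X\to C$ whose fibres are the minimal resolutions of the fibres of $W$.

The morphism $X\to V$ is surjective and generically finite. By Lemma 11 and Theorem 10, it suffices to find a $\pi$-tilting bundle satisfying (V).

*Step 2: a compatible marking.* The Picard group of the generic fibre has a standard basis $h,\ell_1,\dots,\ell_6$, with $-K=3h-\sum\ell_i$. Using the Weyl group, choose the basis so that a fixed ample class on $X$ is nonnegative on the positive roots
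$$\ell_i-\ell_j\ \ (i<j),\qquad h-\ell_i-\ell_j-\ell_k\ \ (i<j<k),\qquad 2h-\textstyle\sum\ell_i.$$
Extend the basis to line bundles on $X$. They restrict to a basis of $\operatorname{Pic}F$ on every closed fibre $F$. A $(-2)$-curve on $F$ has positive ample degree, so its class is a positive root.

Thus $\ell_6$ meets every $(-2)$-curve nonnegatively. On a weak del Pezzo surface, a class $\ell$ with this property and with $\ell^2=K\cdot\ell=-1$ is the class of a $(-1)$-curve. Contract this curve, and repeat the argument with $\ell_5,\dots,\ell_1$. This exhibits $F$ as an iterated blow-up of $\mathbb P^2$, with line class $h$ and total exceptional classes $\ell_1,\dots,\ell_6$, in that order.

*Step 3: an exceptional collection.* We use the standard augmentation of Hille and Perling [HP1, §5]. If $(D_1,\dots,D_m)$ is a full exceptional collection of line bundles on a surface, and $\ell$ is the exceptional class of a point blow-up, then
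$$(D_1+\ell,\dots,D_{i-1}+\ell,\ D_i,\ D_i+\ell,\ D_{i+1},\dots,D_m)$$
is a full exceptional collection on the blow-up.

Start with $(0,h,2h)$. Augment three times at $0$. Then augment three times at $h$, each time twisting the whole collection by minus the new exceptional class. Finally, move the first term to the end, twisting it by $-K$. We obtain line bundles $L_1,\dots,L_9$ on $X$, with classes
$$\ell_3,\ \ \ell_2,\ \ \ell_1,\ \ h-\ell_4,\ \ h-\ell_5,\ \ h-\ell_6,\ \ h,\ \ 2h-\ell_4-\ell_5-\ell_6,\ \ -K.$$

They form a full exceptional collection on each fibre. By base change, they form a relative exceptional collection whose orthogonal is zero. Hence they generate locally over $C$.

Their anticanonical degrees are $1,1,1,2,2,2,3,3,3$. Any two differ by less than $K_F^2=3$. Since $-K_F$ is nef, Serre duality gives $H^2(F,L_i^\vee\otimes L_j)=0$ for all $i,j$.

*Step 4: the tilting bundle.* We use universal extensions as in [HP2], now relative to $C$. Fix $i$ and start with $P=L_i$. For $j=i+1,\dots,9$ in turn, choose a surjection
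$$\mathcal O_C(-a)^{\oplus t}\to R^1\pi_*(P^\vee\otimes L_j).$$
Lift it to an extension
$$0\to L_j\otimes\pi^*\mathcal O_C(a)^{\oplus t}\to P'\to P\to0,$$
and replace $P$ by $P'$. This kills $R^1\pi_*(P^\vee\otimes L_j)$. By exceptionality, it leaves $R\pi_*(P^\vee\otimes L_l)$ unchanged for $l<j$. No $R^2\pi_*$ occurs, by Step 3.

The final bundle $P_i$ therefore satisfies $R^p\pi_*(P_i^\vee\otimes L_l)=0$ for all $l$ and all $p>0$. Locally over $C$, it is an extension of $L_i$ by copies of the $L_j$ with $j>i$. Hence $T=\bigoplus P_i$ is $\pi$-tilting.

It remains to check (V). Let $F$ be a fibre and put $\mathcal E=(T^\vee\otimes T)|_F$. By base change, $H^p(F,\mathcal E)=0$ for $p>0$. Choose a smooth elliptic curve $\Gamma\in|-K_F|$, and consider
$$0\to\mathcal E\to\mathcal E\otimes\omega_F^{-1}\to(\mathcal E\otimes\omega_F^{-1})|_\Gamma\to0.$$
The last term is an iterated extension of line bundles on $\Gamma$ of degree at least $3-2=1$, so it has no $H^1$. Thus $H^p(F,\mathcal E\otimes\omega_F^{-1})=0$ for $p>0$. Since $\omega_X|_F\cong\omega_F$, condition (V) follows. This proves **Theorem A(3)**. ∎

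## References

- **[AT]** T. Aihara, R. Takahashi, *Generators and dimensions of derived categories*, arXiv:1106.0205.
- **[At]** M. Atiyah, *On analytic surfaces with double points*, Proc. Roy. Soc. London A 247 (1958).
- **[BC]** S. Bai, L. Côté, *On the Rouquier dimension of wrapped Fukaya categories and a conjecture of Orlov*, arXiv:2110.10663.
- **[BF]** M. Ballard, D. Favero, *Hochschild dimensions of tilting objects*, arXiv:0905.1444.
- **[BFK]** M. Ballard, D. Favero, L. Katzarkov, *A category of kernels for equivariant factorizations, II: further implications*, arXiv:1310.2656.
- **[Do]** I. Dolgachev, *Classical Algebraic Geometry*, Cambridge University Press, 2012.
- **[FH]** D. Favero, J. Huang, *Rouquier dimension is Krull dimension for normal toric varieties*, arXiv:2302.09158.
- **[HHL]** A. Hanlon, J. Hicks, O. Lazarev, *Resolutions of toric subvarieties by line bundles and applications*, arXiv:2303.03763.
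- **[HP1]** L. Hille, M. Perling, *Exceptional sequences of invertible sheaves on rational surfaces*, Compos. Math. 147 (2011).
- **[HP2]** L. Hille, M. Perling, *Tilting bundles on rational surfaces and quasi-hereditary algebras*, Ann. Inst. Fourier 64 (2014).
- **[HRS]** D. Happel, I. Reiten, S. Smalø, *Tilting in abelian categories and quasitilted algebras*, Mem. Amer. Math. Soc. 120 (1996).
- **[HV]** L. Hille, M. Van den Bergh, *Fourier–Mukai transforms*, in Handbook of Tilting Theory, Cambridge University Press, 2007.
- **[LP]** P. Lank, F. Peng, *Remarks on diagonal dimension for algebraic stacks*, arXiv:2605.13416.
- **[Ol1]** N. Olander, *The Rouquier dimension of quasi-affine schemes*, arXiv:2108.12005.
- **[Ol2]** N. Olander, *The diagonal dimension of curves*, 2024.
- **[Or]** D. Orlov, *Remarks on generators and dimensions of triangulated categories*, Mosc. Math. J. 9 (2009).
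- **[Pi]** D. Pirozhkov, *Rouquier dimension of some blow-ups*, arXiv:1908.08283.
- **[Ro]** R. Rouquier, *Dimensions of triangulated categories*, J. K-Theory 1 (2008).
- **[VdB]** M. Van den Bergh, *Three-dimensional flops and noncommutative rings*, Duke Math. J. 122 (2004).
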